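\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\F{\mathbb F}
\def\Ga{\Gamma}\def\ep{\varepsilon}\def\cC{\mathcal C}
\def\St{\mathrm{St}}\def\Vor{\mathrm{Vor}}\def\tors{\mathrm{tors}}
\DeclareMathOperator{\covol}{covol}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\bf Integral Cohomology of $GL_4(\Z)$ with Coefficients in Large Symmetric Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Horozov computed the rational cohomology of $GL_4(\Z)$ with coefficients in the $(n-4)$-th symmetric power twisted by the determinant. We find the leading order of the torsion in the integral cohomology, in every degree, for even $n\to\infty$. The group $H^5$, which vanishes rationally, has order $\exp\big((\zeta(3)/(138240\pi^2)+o(1))n^4\big)$. In every other degree the torsion has order $e^{o(n^4)}$. The proof uses heights of Voronoi cells, a zero estimate for modular symbols, the Iwasawa algebra of $SL_3(\Z_p)$, and a bound on the divisibility of the classes coming from the boundary.
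\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Main result and applications}

The goal of this paper is to find the size of the groups
$$H^i(GL_4(\Z),S^{n-4}\Z^4\otimes\det).$$
For odd $n$ they are killed by $2$. For even $n$ their ranks are given by the main theorem of Horozov \cite{H1}: the rank is $0$ for $i\ne3$, and for $i=3$ it is the dimension of the space of modular forms of weight $n$. Later work \cite{BD,H2} treats other highest weights, still with rational coefficients. We refine Horozov's theorem to integral coefficients.

\begin{theorem}\label{main}
Let $\chi$ be the determinant or the trivial character. As $n\to\infty$ through even integers,
$$\lim\frac{\log|H^i(GL_4(\Z),S^{n-4}\Z^4\otimes\chi)_\tors|}{n^4}=
\begin{cases}\dfrac{\zeta(3)}{138240\,\pi^2}&\text{for } i=5,\\[2mm] 0&\text{for } i\ne5.\end{cases}$$
\end{theorem}

\begin{corollary}\label{cor}
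For $H^i(SL_4(\Z),S^{n-4}\Z^4)$ the limit is $\zeta(3)/(69120\pi^2)$ for $i=5$ and $0$ otherwise. For every subgroup of finite index in $SL_4(\Z)$ the lower limit in degree $5$ is positive.
\end{corollary}

This is the behaviour predicted by the conjecture of Bergeron and Venkatesh \cite{BV}, with the weight growing instead of the level. For growing weight, Marshall and M\"uller \cite{MaM} proved an asymptotic formula for compact arithmetic hyperbolic $3$-manifolds. M\"uller and Pfaff \cite{MP} obtained the alternating sum over all degrees for cocompact groups. Pfaff and Raimbault \cite{PR} and M\"uller and Rochon \cite{MR} proved exponential growth for hyperbolic manifolds with cusps. For congruence subgroups of $GL_4(\Z)$ of growing level there is numerical evidence \cite{AGMY}.

None of these theorems applies to $GL_4(\Z)$. Moreover, an alternating sum would not suffice, since it mixes degree $5$ with degrees $4$ and $6$ and with the covolumes of the free parts. The main new step is Theorem \ref{symb}, which controls degrees $4$ and $6$. These degrees lie beyond the range reached, for growing level, by the method of \cite{ABFG}. We obtain no error term, and no exact limit for general congruence subgroups.

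\subsection{Computational methods and notation}\label{notation}

Put $\Ga=GL_4(\Z)$ and $k=n-4$, a large even integer. We identify $S^k=S^k\Z^4$ with the integral forms of degree $k$ in $z=(z_1,\dots,z_4)\in\Hom(\Z^4,\C)$. Let $D^k\subset S^k$ be spanned by the $\frac{k!}{a_1!\cdots a_4!}z^a$. The letter $L$ denotes one of the four lattices $S^k\otimes\chi$, $D^k\otimes\chi$. Up to the automorphism $\gamma\mapsto{}^t\gamma^{-1}$, the lattice $L^\vee=\Hom(L,\Z)\otimes\det$ is again one of them. Unless stated otherwise, monomials are orthonormal. Positive constants $C,c$ do not depend on $k$. A number, or the order of a finite group, is called \emph{small} if it is at most $e^{o(k^4)}$.

For a finite complex $K$ of Euclidean lattices put $t_j(K)=\log|H^j(K)_\tors|$. Let $\rho_j(K)$ be the logarithm of the covolume of $H^j(K)/\tors$ in the quotient metric. Writing $\det'$ for the product of the non-zero singular values, we have
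\begin{equation}\label{RT}
\sum_j(-1)^j\log\covol K^j=\sum_j(-1)^j(\rho_j-t_j-\log{\det}'d_j).
\end{equation}
A homomorphism $\varphi$ of Euclidean lattices, defined on $\Lambda$, satisfies
\begin{equation}\label{cov}
\covol(\varphi\Lambda)\le\|\varphi\|^{\operatorname{rank}\varphi}\covol(\Lambda)/\covol(\ker\varphi).
\end{equation}
For an integer matrix $A$, the order of $(\operatorname{coker}A)_\tors$ divides every minor of size $\operatorname{rank}A$. It equals the index of the reductions of rational solutions among all solutions of $Ay=0$ in $\Q/\Z$.

Let $\mathcal P$ be the cone of positive definite $4\times4$ matrices, and $X=\mathcal P/\R_{>0}$. Triangulate the Borel--Serre bordification $\overline X$ equivariantly \cite{BS}. The equivariant cochains of $(\overline X,\partial\overline X)$, $\overline X$ and $\partial\overline X$ form an exact sequence
\begin{equation}\label{ses}
0\to C_c(L)\to C(L)\to C_\partial(L)\to0,
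\end{equation}
with cohomology $H_c^*(L)$, $H^*(L)$, $H_\partial^*(L)$. The ranks of the terms are $O(k^3)$, and the differentials have norm $e^{O(k)}$.

We may replace the underlying chain complexes by others that are homotopy equivalent over $\Q\Ga$. Indeed, a fixed equivalence induces maps of norm $e^{O(k)}$ with bounded denominators. So $t_j$ changes by $O(k^3)$, and $\rho_j$ by $O(k\operatorname{rank}H^j)$. Similarly, restriction to the torsion free congruence subgroup $\Ga(3)$ and transfer give $\log|H^j(\Ga,L)_\tors|=t_j(C(L))+O(k^3)$. The space $X$ has dimension $9$ and orientation character $\det$. Hence, up to such equivalences, \eqref{ses} is Poincar\'e dual to the sequence for $L^\vee$, and
\begin{equation}\label{PD}
t_j(C_c(L))=t_{10-j}(C(L^\vee))+O(k^3).
\end{equation}

Let $\St_m$ be the Steinberg module of $GL_m(\Q)$. The homology of $(\overline X,\partial\overline X)$ is $\St_4$, in degree $3$. So, with the same errors, $H_c^j(L)$ is $\Ext_\Ga^{j-3}(\St_4,L)$. By Bykovskii's theorem \cite{By}, $\St_m$ is generated by symbols $[v_1,\dots,v_m]$, indexed by the bases of $\Z^m$. The defining relations say that the symbol is alternating, is unchanged by $v_i\mapsto-v_i$, and satisfies
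$$[v_1,v_2,\dots]=[v_1+v_2,v_2,\dots]+[v_1,v_1+v_2,\dots].$$

We use the rational computation as an input. Let $m_w$ be the dimension of the space of cusp forms of weight $w$ for $SL_2(\Z)$.

\begin{theorem}[{\cite[Theorems 1.1 and 6.1]{H1}; see also \cite[\S2]{H2}}]\label{rat}
Let $\chi=\det$ and let $k>0$ be even. Then $H^j(L)_\Q$ and $H^j_\partial(L)_\Q$ vanish for $j\ne3$. In degree $3$ the first injects into the second, and their dimensions are $1+m_{k+4}$ and $1+m_{k+4}+m_{k+2}$.
\end{theorem}

Thus for $\chi=\det$ the space $H^*_c(L)_\Q$ lies in degree $4$ and has dimension $m_{k+2}$. For $\chi=1$, duality places $H^*(L)_\Q$ and $H^*_\partial(L)_\Q$ in degree $5$, and $H_c^*(L)_\Q$ in degree $6$.

In Sections 2 and 3 we evaluate the left side of \eqref{RT} for the Voronoi complex. In Sections 4 and 5 we bound $t_4$. In Sections 6 and 7 we bound all remaining terms except $t_5$.

\section{Multiplicative Euler characteristic of the Voronoi complex}

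Let $\Pi$ be the convex hull of the matrices $v\,{}^tv$ with $0\ne v\in\Z^4$. A quadratic form $q$ is a linear function on symmetric matrices, with $\langle q,v\,{}^tv\rangle=q(v)$. A \emph{cell} is a bounded face $\sigma$ of $\Pi$ that meets $\mathcal P$. We write $v\in\sigma$ for its vertices, taking one of each pair $\pm v$.

We recall Voronoi's theory (see \cite{EGS}). There are finitely many cells modulo $\Ga$, and their stabilizers $\Ga_\sigma$ are finite. A cell lies in finitely many proper faces of $\Pi$, all of which are cells. The open cells partition $X$. The chain complex spanned by the cells has homology $\St_4$, in degree $3$. So we may replace $C_c(S^k\otimes\chi)$ by
$$\Vor^j=\bigoplus_{\sigma\bmod\Ga,\ \dim\sigma=j}(S^k\otimes\chi\otimes\mathrm{or}_\sigma)^{\Ga_\sigma}.$$
Put
$$q_z(v)=|z(v)|^2,\qquad\phi_\sigma(z)=\max_{v\in\sigma}\log|z(v)|,\qquad P_\sigma=\{z\in\C^4:\phi_\sigma(z)\le0\}.$$
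We give the summand of $\sigma$ the norm of $L^2(P_\sigma)$. By homogeneity and the mean value inequality on $(1-1/k)P_\sigma$, it agrees up to a factor $k^{O(1)}$ with the supremum norm $\|\cdot\|_\sigma$ on $P_\sigma$.

Consider continuous plurisubharmonic functions $\phi$ on $\C^4\setminus0$ with $\phi(\lambda z)=\phi(z)+\log|\lambda|$. Their \emph{height} $h(\phi)$, a multiple of the Monge--Amp\`ere energy, is continuous for uniform convergence and is determined by
\begin{equation}\label{energy}
h(\max_i\log|z_i|)=0,\qquad\frac d{dt}h(\phi_t)=4\int_{\mathbb P^3}\dot\phi_t\Big(\frac i\pi\partial\bar\partial\phi_t\Big)^3.
\end{equation}
If $\phi(\bar z)=\phi(z)$, Theorem A of Berman and Boucksom \cite{BB} gives
\begin{equation}\label{BB}
\log\operatorname{vol}\{f\in S^k_\R:|f|\le e^{k\phi}\}=h(\phi)k^4/24+o(k^4).
\end{equation}
Set $g_\sigma=|\Ga_\sigma|/2$ and
$$\Theta=\sum_{\sigma\bmod\Ga}(-1)^{\dim\sigma}h(\phi_\sigma)/g_\sigma.$$

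\begin{theorem}\label{vor}
(a) The differential of $\Vor$ has norm $k^{O(1)}$. For each $\ep>0$ and large $k$, all but $\ep k^3$ of its non-zero singular values exceed $k^{-C}$.

(b) $\sum_j(-1)^j\log\covol\Vor^j=-\Theta k^4/24+o(k^4)$.
\end{theorem}

Before the proof we need two lemmas.

\begin{lemma}\label{link}
Let $q\ge0$ be a quadratic form equal to $1$ on the vertices of a cell $\tau$, and different from $1$ on the other vertices of the cells containing $\tau$. Let $\Delta(\tau,q)$ be the set of cells $\sigma\supset\tau$ on which $q\le1$. If $q\ge1$ on $\Z^4\setminus0$, then $\Delta(\tau,q)=\{\tau\}$. Otherwise the cochain complex spanned by $\Delta(\tau,q)$ is acyclic.
\end{lemma}
\begin{proof}
The cone of $\Pi$ transverse to $\tau$ is the cone over a polytope $K$. The proper faces of $K$, including the empty one, correspond to the cells containing $\tau$. The function $q-1$ induces an affine function on $K$ that is non-zero at the vertices. It is positive at some vertex, because $q$ is unbounded on $\Pi$. If it is nowhere negative, we are in the first case. Otherwise the faces on which it is negative form a deformation retract of the part of $\partial K$ in an open half-space, and this part is contractible.
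\end{proof}

For a set $B$ of four independent vectors, let $T_B=\{z:|z(v)|=1\text{ for }v\in B\}$, with Haar probability measure $\mu_B$.

\begin{lemma}\label{mass}
For every cell $\sigma$ we have $\sum_{B\subset\sigma}\mu_B(T_B\cap P_\sigma)=1$. Only those $B$ that are faces of $\sigma$ contribute.
\end{lemma}
\begin{proof}
The map $F(z)=(z(v)^N)_{v\in\sigma}$ is homogeneous of degree $N$ and vanishes only at $0$. Therefore $\int_{\C^4}e^{-|F|^2}F^*(\omega_0^4/4!)=\pi^4N^4$, where $\omega_0$ is the standard K\"ahler form. Expanding $\omega_0^4$ gives
$$1=\sum_B\mathbb E_B\exp\Big(-\sum_{v\in\sigma\setminus B}|z(v)|^{2N}\Big).$$
Under $\mathbb E_B$ the $z(v)$, $v\in B$, are independent and rotation invariant, with standard Gaussian $N$-th powers. Let $N\to\infty$, and note that $|z(v)|\ne1$ almost everywhere on $T_B$ for $v\notin B$. If $B$ contributes, it is the face of $\sigma$ where some $q_z$ is maximal.
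\end{proof}

\begin{proof}[Proof of Theorem \ref{vor}]
(a) The upper bound holds because $P_\sigma\subset P_\tau$ for $\tau\subset\sigma$. For the lower bound we construct an almost invariant acyclic subcomplex of codimension $O(\ep k^3)$.

Let $l=\lfloor\ep k\rfloor$. For a cell $B$ with vertices $v_1,\dots,v_4$ and for $\xi\in T_B$ put
$$K_B(z,\xi)=\Big(\frac{w_1+\dots+w_4}4\Big)^l\sum_{|a|=k-l}w^a,\qquad w_i=z(v_i)\overline{\xi(v_i)}.$$
The coefficients of this polynomial in $w$ lie in $[0,1]$. For $z\in P_B$ it is $O(k^3)$. It is $O(e^{-ck})$ if, in addition, $z$ stays away from the circle $S^1\xi$.

Let $v$ run over the other vertices of the cells containing $B$. For each pattern of signs of the numbers $|\xi(v)|-1$, let $R\subset T_B$ be the compact set where this pattern occurs and all these numbers have modulus at least $\delta$. Choose $\delta$ so that the sets $R$ fill each $T_B$ up to measure $\ep$. The set $\Delta_R=\Delta(B,q_\xi)$ does not depend on $\xi\in R$. It is acyclic by Lemma \ref{link}, because the degenerate form $q_\xi$ takes values below $1$ on $\Z^4\setminus0$.

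The kernel $K_B$ defines a map $\Psi:L^2(R)\to S^k_\C$. Restricting back to $R$ gives an operator $0\le T_R\le1$ of rank $O(k^3)$ and trace $\mu_B(R)\operatorname{rank}S^{k-l}$. Let $W_R$ be its spectral subspace for $[\frac12,1]$.

Fix a cell $\sigma$ and consider the sets $R$ attached to its faces $B$. If $\sigma\notin\Delta_R$, then $R\cap P_\sigma=\emptyset$, and so
\begin{equation}\label{tiny}
\|\Psi w\|_\sigma\le e^{-ck}\|w\|\qquad(w\in L^2(R)).
\end{equation}
The sets $R$ with $\sigma\in\Delta_R$ are disjoint $S^1$-invariant subsets of $P_\sigma$. Hence the composite $\bigoplus L^2(R)\to S^k_\C\to\bigoplus L^2(R)$, taken over these sets, equals $\bigoplus T_R+O(e^{-ck})$. This has two consequences. First,
$$c\|w\|\le\|\Psi w\|_\sigma\le k^C\|w\|\qquad(w\in\textstyle\bigoplus W_R).$$
Second, all but $\operatorname{rank}S^k$ of the eigenvalues of $\bigoplus T_R$ are $O(e^{-ck})$. By Lemma \ref{mass} the trace is $(1-O(\ep))\operatorname{rank}S^k$. It follows that $\Psi(\bigoplus W_R)$ has codimension $O(\ep k^3)$ in $S^k_\C$.

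Let $\mathcal W$ be the complex of $\Ga$-invariants in $\prod_{B,R}W_R\otimes C^*(\Delta_R)\otimes\chi$. It is acyclic, with a contraction of bounded norm. The map $\Psi:\mathcal W\to\Vor_\C$ distorts norms by at most $k^{O(1)}$, and its image has codimension $O(\ep k^3)$. By \eqref{tiny} it commutes with $d$ up to $O(e^{-ck})$. So the total differential of $\Vor$ has at least $\frac12\dim\mathcal W$ singular values above $k^{-C}$. Its rank is at most $\frac12\operatorname{rank}\Vor$, and (a) follows.

(b) Fix $\sigma$. Put $G=\Ga_\sigma/\pm1$ and $g=|G|$. Let $\Lambda_k\subset S^k$ be the sublattice on which $G$ acts by $\psi=\chi\cdot\mathrm{or}_\sigma$. For a lattice $\Lambda$ let $N(\Lambda)$ be the logarithm of the number of its points with $\|f\|_\sigma\le1$. Changing the radius by a bounded factor changes $N$ by $O(k^3)$. The monomials in the $z(v)$, $v\in\sigma$, and their symmetrizations have bounded norm and span $S^k_\Q$ and $(\Lambda_k)_\Q$. So Minkowski's theorem and a packing argument give $N=-\log\covol+O(k^3\log k)$ for both lattices.

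Since $G$ has a free orbit on $\mathbb P^3$, there are integral forms $p_1,\dots,p_g$ of one even degree with $P=\det(\gamma p_i)_{\gamma,i}\ne0$. For a form $F$ of even degree, the equations $\psi(\gamma)\gamma F=\sum_i(\gamma p_i)f_i$, $\gamma\in G$, have a unique solution in rational functions $f_i$. By uniqueness the $f_i$ transform by $\psi$. Thus $(f_i)\mapsto\sum p_if_i$ and $F\mapsto(P^2f_i)$ are injections of bounded norm $\Lambda_k^g\to S^{k+e}$ and $S^{k-e'}\to\Lambda_k^g$, with fixed $e,e'$. By \eqref{BB} we get $gN(\Lambda_k)=h(\phi_\sigma)k^4/24+o(k^4)$.
\end{proof}

\section{The alternating sum of the heights}

\begin{theorem}\label{const}
$|\Theta|=\zeta(3)/(5760\pi^2)$.
\end{theorem}

We convert $\Theta$ into the integral of an invariant form. The resulting expression is of the kind found by Bismut, Ma and Zhang \cite{BMZ} for the analytic torsion of compact manifolds. In this section sums and integrals are taken modulo $\Ga^+=SL_4(\Z)/\pm1$, with orbifold weights. We write $\sum^\pm$ for such a sum over the cells with signs $(-1)^{\dim\sigma}$. Then $\sum^\pm h(\phi_\sigma)=2\Theta$. Also $\sum^\pm1=0$, by Lemmas \ref{mass} and \ref{link}.

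\subsection{The height of one cell}

Put $Y=\mathbb P^3(\C)$, $\ell(x)=\log\det x$ and $f(x,z)=\log\langle q_z,x\rangle-\ell(x)/4$. On $X\times Y$ define invariant forms
$$\theta=d_xf,\qquad\Omega=\frac1{2\pi i}\,d\,\partial_zf=\omega+\frac i{4\pi}d\theta,$$
where $\omega$ is real. Each term of $\Omega$ contains a holomorphic differential on $Y$, so $\Omega^4=0$. Therefore the following $7$-form is closed:
$$\beta=\tfrac12\theta(\Omega^3+\Omega^2\bar\Omega+\Omega\bar\Omega^2+\bar\Omega^3)=2\theta\omega\big(\omega^2-(d\theta/4\pi)^2\big).$$

Let $x_\sigma$ be the point of $\sigma$ where $\ell$ is maximal, and put $\ell'=\ell-\ell(x_\sigma)$. For $s>0$ the strictly concave function $\log\langle q_z,x\rangle+s\ell'(x)$ attains its maximum $\psi_s(z)$ on $\sigma\cap\mathcal P$ at a single point $x_s(z)$. This point is a semialgebraic, locally Lipschitz function of $(1/s,z)$, and $x_\infty=x_\sigma$. Let $\cC_\sigma$ be the $7$-chain $(s,z)\mapsto(x_s(z),z)$.

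The functions $\psi_s$ are plurisubharmonic and $C^{1,1}$. They tend uniformly to $2\phi_\sigma$ as $s\to0$, and to $\log\langle q_z,x_\sigma\rangle$ as $s\to\infty$. In both limits $s\ell'(x_s)\to0$ uniformly. We have $\partial_s\psi_s=\ell'$, and $\omega$ restricts to $\frac i{2\pi}\partial\bar\partial\psi_s$ on each slice of $\cC_\sigma$.

On a smooth piece of $\cC_\sigma$ the point $x$ is critical in a fixed open face, so $\theta=-(s+\frac14)d\ell$. Hence
$$\beta=2\ell'\,ds\,\omega^3-d\big(2(s+\tfrac14)\ell'\omega^3\big).$$
By \eqref{BB}, $h(\frac12\log\langle q_z,x\rangle)=h_0+\frac12\ell(x)$ for a constant $h_0$. Integrating and using \eqref{energy}, we obtain
\begin{equation}\label{onecell}
h(\phi_\sigma)=h_0+\tfrac12\ell(x_\sigma)-\lim_{s_0\to0}\int_{\cC_\sigma,\ s\ge s_0}\big(\beta+\tfrac12d\ell\,\omega^3\big).
\end{equation}

\subsection{Summation over the cells}

To a positive definite form $\xi$ with $\langle\xi,x\rangle=1$ attach the covector $a=\xi-x^{-1}/4\in T^*_xX$. Let $\lambda$ be the least eigenvalue of $x\xi$. Let $N_\sigma$ be the set of such pairs $(x,\xi)$ for which $x\in\sigma\cap\mathcal P$ maximizes $\xi$ on $\sigma$. It is an open part of the normal cycle of $\sigma$ (see \cite{Fu}). So it is a locally finite $9$-cycle, and the orientation of its piece over a face $\tau$ depends only on $\tau$.

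Consider the covector
$$u=(1-t)a-t\theta\qquad\text{on }N_\sigma\times Y\times[0,1].$$
The condition $x=x_s(z)$ says that $x$ maximizes $q_z/\langle q_z,x\rangle+sx^{-1}$. For this form $a=\theta/(1+4s)$ and $\lambda=s/(1+4s)$. Thus the zeros of $u$ with $t>0$ form $\cC_\sigma$. For fixed $(t,z)$ the zero is the maximum of a strictly concave function, so it has local degree $1$ on the normal cycle. Hence $\cC=\sum^\pm\cC_\sigma$ is the zero cycle of $u$ on $N\times Y\times(0,1)$, where $N=\sum^\pm N_\sigma$.

By Lemma \ref{link} most pieces of $N$ cancel. For each cell $\tau$ there remains, with multiplicity $\pm1$, the piece
$$x\in\tau\cap\mathcal P,\qquad\xi=1\text{ on }\tau,\qquad\xi\ge1\text{ on }\Z^4\setminus0.$$
For fixed $\tau$ these $\xi$ form a compact set of positive definite forms. So $\lambda$ is comparable to the least eigenvalue of $x$. Over the top cells $N$ is a graph, so it projects to $X$ with degree $\pm1$.

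\begin{lemma}\label{cusp}
Use $GL_4(\R)$-invariant metrics, with $x\in\mathcal P$. Modulo $\Ga^+$, the part of $\cC$ with $\ep\le\lambda\le2\ep$ has volume $O(\ep^c)$. The $15$-chain $\Sigma_\ep$ swept out by $(x,z,u/|u|)$ on $(N\cap\{\lambda=\ep\})\times Y\times[0,1]$ also has volume $O(\ep^c)$.
\end{lemma}
\begin{proof}
Consider semialgebraic sets of bounded complexity in a fixed compact set. One of dimension $d$ is covered by $O(r^{-d})$ balls of radius $r$, and has volume $O(r^d)$ in each such ball \cite{YC}. So if it lies within distance $r$ of one of smaller dimension, its volume is $O(r)$. Multiplicities are bounded as well.

Fix $\tau$ and write $x=\sum_{v\in\tau}t_v\,v\,{}^tv$ with $\sum t_v=1$. Divide the range of each $t_v$ into $[0,\ep]$ and dyadic intervals. This gives $|\log\ep|^{O(1)}$ boxes. In each box the points with $\ep\le\lambda\le2\ep$ are at bounded distance from one another. We move them to a fixed compact set by $GL_4(\R)$, which does not affect complexity.

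The vectors with $t_v\ge C\ep$ do not span $\R^4$. So there is a threshold $T$ such that no $t_v$ lies in $(\delta^2T,T)$, where $\delta=\ep^c$, and the vectors with $t_v\ge T$ span a proper subspace $W\ne0$. Fix a complement $W'$, and let $v'$ be the component of $v$ in $W'$. Put
$$x_W=\sum_{v\in W}t_v\,v\,{}^tv,\qquad x'=\sum_{v\notin W}t_v\,v'\,{}^tv'.$$
By the Cauchy--Schwarz inequality, $(x,\xi)$ is within $O(\delta)$ of $(x_W\oplus x',\xi|_W\oplus0)$. We may normalize $\sum_{v\in W}t_v=1$. If the vertices in $W$ span a $d$-dimensional subspace of $S^2W$, then $x_W$ depends on $d-1$ parameters and $\xi|_W$ satisfies $d$ independent linear conditions. Hence $(x,a)$ is within $O(\delta)$ of a semialgebraic set $\mathcal L$ with
$$\dim\mathcal L\le\dim S^2W+\dim S^2W'-1\le6.$$

Where $|u|\ge\delta^{1/2}$, the point $(x,z,u/|u|)$ is within $O(\delta^{1/2})$ of the image of $\mathcal L\times Y\times[0,1]$. This image has dimension at most $13$.

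Where $|u|\le\delta^{1/2}$, the directions of $a$ and $\theta$ differ by $O(\delta^{1/2})$, since $|a|$ and $|\theta|$ are bounded below. The direction of $\theta$ determines $z$ up to conjugation. For each point of $\mathcal L$ choose semialgebraically a direction $\theta/|\theta|$ nearest to that of $a$, and take the corresponding points $z$. This gives a set $\mathcal L'\subset\mathcal P\times Y$ of dimension at most $6$. By the {\L}ojasiewicz inequality $(x,z)$ is within $O(\ep^c)$ of $\mathcal L'$. In particular this holds on the $7$-chain $\cC$. Finally, this part of $\Sigma_\ep$ is within $O(\ep^c)$ of the sphere bundle over $\mathcal L'$, which has dimension at most $14$.
\end{proof}

By the lemma, $\beta$ and $d\ell\,\omega^3$ are absolutely integrable on $\cC$. The chain $\cC$ is locally finite, with boundary $\sum^\pm\{x_\sigma\}\times Y$. Apply Stokes' theorem to $\max(\ell+T,0)\,\omega^3$ and let $T\to\infty$. This gives $\int_\cC d\ell\,\omega^3=\sum^\pm\ell(x_\sigma)$. So \eqref{onecell} yields $2\Theta=-\int_\cC\beta$.

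On the unit sphere bundle of $T^*X$ let $\Upsilon$ be half the invariant Euler form of the vertical tangent bundle. It is a closed $8$-form with integral $1$ on the fibres. Apply Stokes' theorem to $\beta\Upsilon$ on the closure of the graph of $u/|u|$ over $(N\cap\{\lambda\ge\ep\})\times Y\times[0,1]$. The boundary has four parts.
\begin{itemize}
\item The sphere bundle over $\cC$ gives $\pm\int_{\cC,\,\lambda\ge\ep}\beta$.
\item The part $\Sigma_\ep$ gives $O(\ep^c)$.
\item The part $t=0$ gives zero. There $u$ does not depend on $z$, and $\int_Y\beta$ is an invariant $1$-form on $X$, hence zero. The zeros of $a$ are isolated, so the sets above them have dimension at most $14$.
\item The part $t=1$ gives the integral over $N\cap\{\lambda\ge\ep\}$ of an invariant $9$-form on $X$.
\end{itemize}
Letting $\ep\to0$, we find
\begin{equation}\label{local}
2\Theta=\pm\frac12\int_{\Ga^+\backslash(X\times Y)}\beta\wedge e(\theta^\perp),
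\end{equation}
where $\theta^\perp\subset T^*X$ has rank $8$.

\subsection{Characteristic classes}

The invariant forms on $X$ are the cohomology of $X_d=SU(4)/SO(4)$. A basis is $1,e,\kappa,\kappa e$, where $e$ is the Euler form of the standard rank $4$ bundle and
$$\kappa=\frac{\tr\varpi^5}{30(2\pi)^3},\qquad\varpi=x^{-1}dx\quad(\det x=1).$$
Up to sign, $\kappa$ corresponds to the suspension of $c_3$ in $H^5(SU(4),\Z)$, pulled back by $g\mapsto g\,{}^tg$. By the Leray--Hirsch theorem, the cohomology of invariant forms on $X\times Y$ is free over this algebra on $1,\omega,\omega^2,\omega^3$. So $[\beta]=[b\,\omega]$ with $b=\int_Y\beta\,\Omega^2$.

Project the connections $d+t\varpi$, $0\le t\le1$, to the tautological line bundle. Up to sign, the first Chern forms run linearly from $\Omega$ to $\bar\Omega$. Thus $\beta\,\Omega^2=\frac12\theta\sum_{j=0}^5\Omega^j\bar\Omega^{5-j}$ is $\pm\pi i$ times the Chern--Simons form of $c_1^6$. Integration over $Y$ takes $c_1^6$ to the third Segre form. (This is classical for unitary connections. It extends to all connections because both sides are polynomial in the connection.) The Segre form is $\pm2\,\mathrm{ch}_3$ plus products, and the products do not contribute because $\tr\varpi^{2j}=0$. The Chern--Simons form of $\mathrm{ch}_3$ is
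$$\pm\frac{\tr\varpi^5}{2(2\pi i)^3}\int_0^1(t^2-t)^2dt=\pm\frac{\tr\varpi^5}{60(2\pi i)^3}.$$
Therefore $b=\pm\pi\kappa$.

We compute $\int_Y\omega\,e(\theta^\perp)$ by localization for the maximal torus of $SO(4)$. Let $\pm y_1,\pm y_2$ be its weights on $\C^4$. At the fixed point of weight $y_1$ we have $\omega=-y_1$. The Euler class of $Y$ there is $-2y_1(y_1^2-y_2^2)$, and that of $\theta^\perp$ is $4y_1y_2(y_1^2-y_2^2)$. The covector $\theta$ is the same at the point of weight $-y_1$ and is opposite at the other two. So each of the four points contributes $2y_1y_2$, and the integral is $\pm8e$. Now \eqref{local} becomes
$$|\Theta|=2\pi\Big|\int_{\Ga^+\backslash X}\kappa e\Big|.$$

We have $\int_{X_d}\kappa e=\pm1$. Indeed, projecting a fixed vector to the Lagrangian $g\R^4$ gives a section that vanishes transversally along a translate of $SU(3)/SO(3)$. There $\kappa$ is pulled back from $S^5$ by the first column map. This map has degree $\pm1$, because a generic unit vector is the first column of exactly one symmetric matrix in $SU(3)$.

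For the Chevalley volume form, $SL_4(\Z)\backslash SL_4(\R)$ has volume $\zeta(2)\zeta(3)\zeta(4)$ by Siegel's formula, and $SU(4)$ has volume $(2\pi)^9/(1!\,2!\,3!)$. Since $-1$ acts trivially on $X$,
$$|\Theta|=2\pi\cdot\frac{2\cdot12\,\zeta(2)\zeta(3)\zeta(4)}{(2\pi)^9}=\frac{\zeta(3)}{5760\pi^2}.$$
This proves Theorem \ref{const}.

\section{Modular symbols for $GL_3(\Z)$}

In this section we collect the facts in rank $3$ that are needed in rank $4$.

\begin{lemma}\label{rank3}
Let $\Ga'\subset SL_3(\Z)$ be torsion free of finite index, and let $F:\St_3\to V=S^j\Q^3$ be $\Ga'$-equivariant. Then $\partial_1\partial_2\partial_3F([e_1,e_2,e_3])=0$.
\end{lemma}
\begin{proof}
We may assume $j\ge3$. The Tits building gives an exact sequence
$$0\to\St_3\to\Z[\text{flags}]\to\Z[\text{vertices}]\to\Z\to0.$$
The resulting map $\Hom_{\Ga'}(\St_3,V)\to H^2(\Ga',V)$ is the map $H_c^2\to H^2$. It vanishes: interior classes are represented by square integrable harmonic forms, and there are none because $V$ is not self-dual \cite[II.6.12]{BW}. Hence there is an extension $E$ of $\Z[\text{vertices}]$ by $V$, with an equivariant map $\varphi:\Z[\text{flags}]\to E$ that lifts the boundary map and extends $F$.

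For a vertex $P$, let $U_P$ be the intersection of $\Ga'$ with the unipotent radical of its stabilizer. By Kostant's theorem, $H^1(U_P,V)$ is irreducible of dimension $j+2$ for the Levi quotient. So it has no invariants under $\Ga'_P$, and $P$ has a lift $a_P\in E$ fixed by $U_P$.

For a flag $l\subset W$, the element $\varphi(l\subset W)-a_W+a_l\in V$ is fixed by $U_l\cap U_W$. Therefore it lies in $S^jW$. Summing around the standard apartment, we see that $F([e_1,e_2,e_3])$ is a sum of polynomials each of which omits a variable.
\end{proof}

Let $r_1,\dots,r_m$ generate the left ideal of $\Z[SL_3(\Z)]$ that annihilates the generator $[e_1,e_2,e_3]$ of $\St_3$. Put $\Delta=\sum r_i^*r_i$, where $\gamma^*=\gamma^{-1}$. Then $\Delta$ also annihilates $[e_1,\dots,e_4]\in\St_4$. Setting $z_4=1$ identifies the $SL_3(\Z)$-module $S^k$ with the polynomials of degree at most $k$ in $z_1,z_2,z_3$.

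\begin{proposition}\label{primes}
(a) Fix a prime $p$ and $\delta>0$. There is an $s$ such that, for large $k$, every finite subgroup of $p^s\ker(\Delta\,|\,S^k\otimes\Q_p/\Z_p)$ is generated by $\delta k^3$ elements.

(b) Fix $\ep>0$. Uniformly for primes $\ep k<p\le k$, the kernel of $\Delta$ on any subquotient of $S^k\otimes\F_p$ has dimension $o(k^3)$.
\end{proposition}

Letting an Iwasawa algebra act on large algebraic representations is an idea of Ardakov and Wadsley \cite{AW}. Here we need to control elementary divisors as well as ranks.

\begin{proof}
We use three known facts.
\begin{itemize}
\item The $\ell^2$-Betti numbers of $SL_3(\Z)$ vanish \cite{Bo,Ga}.
\item Consider finite sets with an action of a group, in which each $\gamma\ne1$ fixes a proportion of points tending to $0$. On them the normalized nullity of a matrix over the integral group ring tends to its $\ell^2$-nullity \cite{Lu,ES}.
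\item Let $G_n\subset SL_3(\Z_p)$ be the subgroup of level $p^n$, and let $\Lambda=\Z_p[[G_2]]$. For a finitely generated $\Lambda$-module $M$, the ratio $\operatorname{rank}_{\Z_p}M_{G_n}/[G_2:G_n]$ tends to the rank of $M$ (Harris' theorem, see \cite{BLLS}).
\end{itemize}
By Borel--Serre duality, the nullity of $\Delta$ on $\Q[SL_3(\Z/p^n)]$ is the third Betti number of the congruence subgroup. It follows that $M=\Z_p[[SL_3(\Z_p)]]/\Z_p[[SL_3(\Z_p)]]\Delta$ is a torsion $\Lambda$-module.

(a) Choose $0\ne\mu\in\Lambda$ that kills $1\in M$. Then $\ker\Delta\subset\ker\mu$. So it suffices to find $s$ such that at most $\delta k^3$ elementary divisors of $\mu$ on $S^k\otimes\Z_p$ are divisible by $p^s$.

The measure $\mu$ does not kill all polynomials. To see this, take a point over a cubic extension of $\Q_p$ with linearly independent coordinates. Its orbit map is injective, and polynomials are dense in the continuous functions on the compact orbit \cite{Ka}.

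Expand $(1+p^2y)^{a_i}$ by the binomial series, where $y$ is linear in the $z_j/z_i$. We see that the elements of $G_2$ act by operators
$$z^a\mapsto\sum_{\nu\in\Z^3}c_\nu(a)z^{a+\nu},$$
where the $c_\nu\in\Z_p\langle a_1,a_2,a_3\rangle$ are restricted power series tending to $0$. These operators form a $p$-adically complete ring, in which $G_n\equiv1\bmod p^{n-1}$. Hence $\mu$ has the same form. After dividing it by a power of $p$, some reduction $\bar c_\nu\in\F_p[a]$ is non-zero. Let $\nu_0$ be the lexicographically largest such $\nu$.

For the box $I=\{0,\dots,N-1\}^3$ and $b\in\Z_p^3$ consider the matrix
$$A(b)=\big(c_{a'+\nu_0-a}(b+a)\big)_{a',a\in I}.$$
It is triangular modulo $p$. So $\det A$ is a restricted power series with reduction $\prod_{a\in I}\bar c_{\nu_0}(b+a)$. Substitute $b_2+b_1^r$ for $b_2$ and $b_3+b_1^{r^2}$ for $b_3$, where $r>\deg\bar c_{\nu_0}$. This preserves Haar measure. It makes every factor a constant multiple of a monic polynomial in $b_1$, of a degree $d$ independent of $a$ and $N$.

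By Weierstrass preparation, for fixed $b_2,b_3$ the series $\det A$ is a unit times a monic polynomial of degree $dN^3$. Since $\int_{\Z_p}v_p(b_1-\alpha)\,db_1\le1$ for every integral $\alpha$, the mean of $v_p(\det A)$ is at most $dN^3$. So on average at most $dN^3/s$ elementary divisors of $A(b)$ are divisible by $p^s$. Their number depends only on $b\bmod p^s$.

Modulo $p^s$ only the shifts $|\nu|\le w$ occur, for some $w=w(s)$. Fill the simplex of exponents with boxes $b+I$ whose period is prime to $p$ and whose gaps have size between $3w$ and $3w+p$. The points $b$ equidistribute modulo $p^s$ as $k\to\infty$. The submatrix of $\mu$ with columns $\bigcup(b+I)$ and rows $\bigcup(b+\nu_0+I)$ is congruent to $\bigoplus A(b)$ modulo $p^s$. Hence the proportion of elementary divisors of $\mu$ divisible by $p^s$ is at most $d/s+O((w+p)/N)+o(1)$. Choose first $s$ and then $N$ large.

(b) The ideal $J=(z_j^p-z_j)_{j\le3}$ is invariant, and $J^i/J^{i+1}\cong\F_p[\F_p^3]\otimes S^i\Z^3$. The module $S^k\otimes\F_p$ embeds in $\F_p[z]/J^r$ when $r>1/\ep$. The nullity of an operator is subadditive in extensions and does not increase on subquotients. So it suffices to show, for fixed $W=S^i\Z^3$, that the nullity of $\Delta$ on $\F_p[\F_p^3]\otimes W$ is $o(p^3)$.

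Take the module $M$ for the prime $2$. Tensoring with $W^*$ is exact and preserves free $\Lambda$-modules, so $M\otimes W^*$ is again torsion. Thus the normalized nullity of $\Delta$ on $\Q[SL_3(\Z/2^n)]\otimes W$ tends to $0$. The operator is a fixed matrix over $\Z[SL_3(\Z)]$, so by the second fact the same holds on $\Q[\F_p^3]\otimes W$ as $p\to\infty$. By Hadamard's inequality all minors are at most $C^{p^3}$. Therefore reduction modulo $p$ lowers the rank by only $O(p^3/\log p)$.
\end{proof}

\section{Modular symbols for $GL_4(\Z)$}

\begin{theorem}\label{symb}
For each of the four lattices $L$, the group $\Hom_\Ga(\St_4,L\otimes\Q/\Z)$ is small. Consequently $t_j(C_c(L))=o(k^4)$ for $j\le4$.
\end{theorem}

Since $H^3_c(L)_\Q=0$, this group is the torsion subgroup of $\Ext^1_\Ga(\St_4,L)$. So it is finite, and the first assertion implies the second.

An equivariant map is determined by its value $f$ on $[e_1,\dots,e_4]$. Put $\eta=1$ for $\chi=1$ and $\eta=-1$ for $\chi=\det$. The conditions on $f$ are:
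\begin{itemize}
\item[(R1)] changing the sign of a variable multiplies $f$ by $\eta$, and exchanging two variables multiplies it by $-\eta$;
\item[(R2)] $f(z_1,z_2,\dots)=f(z_1+z_2,z_2,\dots)+f(z_1,z_1+z_2,\dots)$.
\end{itemize}

We study $f$ through its jets at primitive points $x\in\Z^4$. Put $|x|=\max|x_i|$. For $r\le k$ let $J_x$ be the quotient of $S^k$ by the forms vanishing to order $r$ at $x$. It is free of rank $O(r^3)$. A \emph{jet solution} of size $H$ with values in an abelian group $A$ is a family $f_x\in J_x\otimes A$, $|x|\le H$, that satisfies all instances of (R1) and (R2) involving only such points.

\begin{lemma}\label{jets}
Let $\mathcal D=\partial_1\partial_2\partial_3\partial_4$. For a jet solution with values in $\Q$, each $\mathcal Df_x$ vanishes to order $r-4$.
\end{lemma}

The proof is a version for jets of the correspondence between Dedekind symbols and their reciprocity laws (compare \cite{Fk}).

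\begin{proof}
We regard $J_x\otimes\Q$ as the space of jets of homogeneous functions of degree $k$. Let $g$ be a $\Z^3$-periodic family of rational jets at the points of $\Q^3$. Suppose that it is supported at the points of exact denominator $N$, and satisfies (R1) and (R2) in three variables. By Bykovskii's presentation, the Taylor terms of degree $j$ at a given point are the value on $[e_1,e_2,e_3]$ of a map $\St_3\to S^j\Q^3$, equivariant for the subgroup of level $3N$. So $\partial_1\partial_2\partial_3g=0$ by Lemma \ref{rank3}. Put
$$\Phi g=\sum_{i=1}^4(-\eta)^{4-i}z_i^k\,g\big((z_j/z_i)_{j\ne i}\big),$$
where the $i$-th term is zero at points with $x_i=0$. Then $\mathcal D\Phi g=0$.

The family $\Phi g$ satisfies (R1), because $k$ is even. Its terms $i=3,4$ satisfy (R2). Up to sign, the other two add up to $G(z_1;z_2)-\eta G(z_2;z_1)$, where $G(u;v+u)=G(u;v)$ and $G(u;-v)=\eta G(u;v)$. This sum satisfies (R2), since $G(z_1+z_2;z_1)=\eta G(z_1+z_2;z_2)$. So $\Phi g$ is a jet solution. It vanishes for $|x|<N$.

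We show by induction on $N$ that every jet solution $f$ is a sum of these. Suppose that $f_x=0$ for $|x|<N$, where $N\le H$. For $y\in(-1,1)^3$ of exact denominator $N$, define $g$ at $y$ by
$$f_{(Ny,N)}=z_4^k\,g(z_1/z_4,z_2/z_4,z_3/z_4).$$
If $y_1<0$, apply (R2) in the variables $z_1,z_4$. The last term is at a point with $|x|<N$, so $g$ takes the same value at $y$ and $y+e_1$. Hence $g$ extends periodically. It satisfies (R1). It satisfies (R2), as we see by choosing representatives $y_1\in[0,1)$ and $y_2\in(-1,0]$.

The difference $f-\Phi g$ vanishes at all points with $|x|\le N$ that have at most one coordinate equal to $\pm N$. Relation (R2) expresses the jet at $(N,N,x_3,x_4)$ through the jet at $(0,N,x_3,x_4)$. So the difference vanishes for all $|x|\le N$.
\end{proof}

The next lemma is a zero estimate. What matters is that the exponent is less than $1$.

\begin{lemma}\label{zero}
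For each integer $\nu\ge1$ there are integers $H\le C\nu^{11/12}$ and $Q=Q(\nu)\ge1$ with the following property. If a form $g$ of degree less than $\nu s$, with coefficients in an abelian group, vanishes to order $3s$ at all primitive $x$ with $|x|\le H$, then $Q^sg=0$.
\end{lemma}
\begin{proof}
A space with a basis $u_1,\dots,u_d$ of integer vectors contains the hyperplanes spanned by the vectors $a_iu_i+b_iu_d$, $i<d$, with $a_i>0$. Different tuples $(b_i/a_i)$ give different hyperplanes. So we obtain $\nu$ of them with $a_i,|b_i|\le C\nu^{1/(2d-2)}$. Starting from $\Q^4$, do this for $d=4,3,2$. We arrive at lines spanned by integer vectors of size at most $C\nu^{1/6+1/4+1/2}=C\nu^{11/12}$.

Let $\Lambda$ be the lattice of integer points in one of these spaces. Let $l_1,\dots,l_\nu$ be primitive equations of its chosen hyperplanes. For $i\ne j$ write $l_i=al'+bl_j$, where $l',l_j$ are part of a basis and $a\ne0$. Then $(al')^{2s}\in(l_i^s,l_j^s)$, and multiplication by $l'$ is injective modulo $l_j^s$. So $l_j^s\mid l_i^sF$ implies $l_j^s\mid a^{2s}F$. Repeating this, we find an integer $q\ge1$ such that $q^sF$ is divisible by $\prod l_i^s$ whenever $F$ is divisible by each $l_i^s$. If $\deg F<\nu s$, then $q^sF=0$.

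Suppose that $g$ vanishes to order $(j+1)s$ along the chosen hyperplanes of $\Lambda$. The above applies to the restrictions to $\Lambda$ of its divided derivatives of order at most $js$. So $q^sg$ vanishes to order $js+1$ along $\Lambda$. Use this for $j=2,1,0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symb}]
First let $L=S^k\otimes\chi$, and let $\mathcal S\subset S^k\otimes\Q/\Z$ be the group of solutions of (R1) and (R2). Fix a large $\nu$, take $H$ and $Q$ from Lemma \ref{zero}, and put $s=\lceil k/\nu\rceil$ and $r=3s+4$.

For $|x|\le H$ choose integral coordinates $w_1,\dots,w_4$, with coefficients $H^{O(1)}$, in which $x=(0,0,0,1)$. The monomials in $w$ of degree less than $r$ in $w_1,w_2,w_3$ form a basis of $J_x$. In these bases the equations for jet solutions have $O(H^4r^3)$ unknowns. Their coefficients are at most $H^{O(r)}\sum_{j<r}\binom kj=e^{O(r\log\nu)}$. So, for large $k$, the reductions of rational jet solutions have index at most
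$$\exp\big(O(H^4r^4\log\nu)\big)=\exp\big(O(\nu^{-1/3}\log\nu)\,k^4\big)$$
among the jet solutions with values in $\Q/\Z$. The implied constants are absolute.

By Lemmas \ref{jets} and \ref{zero}, we have $Q^s\mathcal Df=0$ on a subgroup of $\mathcal S$ of at most this index. For the coefficients of $f$ this means $Q^sa_1a_2a_3a_4f_a=0$. Passing to a further subgroup $\mathcal S'$ of index $e^{O(k^3\log k)}$, we get $Q^sf_a=0$ whenever all $a_i>0$.

Project $\mathcal S'$ to these coefficients. The image is a subquotient of $\mathcal S\subset\ker\Delta$ that is killed by $Q^s$. By Proposition \ref{primes}(a), applied to the primes dividing $Q$, it has order at most $e^{O_\delta(k^3)}Q^{s\delta k^3}$ for every $\delta>0$. So it is small. The kernel lies in the finite set of solutions of a system with $O(k^2)$ unknowns and coefficients $e^{O(k)}$. So it has order $e^{O(k^3)}$. Therefore
$$\limsup k^{-4}\log|\mathcal S|\le C\nu^{-1/3}\log\nu,$$
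and we let $\nu\to\infty$.

Now let $L=D^k\otimes\chi$. The kernel of $D^k\otimes\Q/\Z\to S^k\otimes\Q/\Z$ is $S^k/D^k$. So it suffices to show that $\Delta$ has small kernel on $S^k/D^k$. The $p$-part of a multinomial coefficient $k!/a_1!\cdots a_4!$ is at most $k^3$, and it is $1$ for $p>k$. By Chebyshev's bound, the primes $p\le\ep k$ contribute at most $e^{O(\ep k^4)}$. For $\ep k<p\le k$, the $p$-part of $S^k/D^k$ is an extension of at most three quotients of $S^k\otimes\F_p$. By Proposition \ref{primes}(b) these primes contribute at most $\prod_{p\le k}p^{o(k^3)}=e^{o(k^4)}$. Let $\ep\to0$.
\end{proof}

\section{Boundary cohomology of $GL_4(\Z)$}

Call a sequence of real matrices of size $O(k^3)$ \emph{moderate} if for every $\delta>0$ there is an $\ep>0$ such that, for large $k$, any product of at most $\ep k^3$ singular values is at most $e^{\delta k^4}$. Matrices of norm $e^{O(k)}$ are moderate. By Weyl's inequalities, sums and products of moderate sequences are moderate.

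\begin{theorem}\label{bdry}
(a) The torsion of $H^*_\partial(L)$ is small.

(b) The lattice $H^j_\partial(L)/\tors$ has small covolume. Each of its sublattices, of any rank, has covolume at least $e^{-o(k^4)}$, uniformly.

(c) There is a moderate operator $g$ on $C_\partial(L)_\R$ with $dgd=d$.
\end{theorem}

The reduction to one unipotent element follows the idea of rebuilding in \cite{ABFG}.

\begin{proof}
It suffices to treat $\Ga'=\Ga(3)$, where the cohomology will be seen to have rank $O(k^2)$. The statements descend to $\Ga$ by restriction and transfer, using \eqref{cov} for the upper bound in (b).

The chain complex of $\partial\overline X$ is equivariantly quasi-isomorphic to that of the Tits building. So it is an iterated cone of shifts of modules $\Z[\Ga'/\Ga'_P]$. Up to conjugation in $\Ga$, there is a subnormal series $\langle u\rangle\subset U_P\cap\Ga'\subset\Ga'_P$, where $U_P$ is the unipotent radical and $u$ is the substitution $z_4\mapsto z_4+3z_1$. Both quotients have finite classifying spaces. Hence the chain complex is an iterated cone of shifts of the complexes $u-1:\Z\Ga'\to\Z\Ga'$ and their conjugates. We may therefore replace the boundary cochains by a complex $K$ with a fixed finite filtration whose graded pieces are $u-1:L\to L$.

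In each piece take the monomials divisible by $z_4$ in the source and those divisible by $z_1$ in the target. They define a square, block triangular submatrix $U$ of the total differential. The remaining monomials span a lattice $E$ of rank $O(k^2)$. Each diagonal block of $U$ is a sum of $O(k^2)$ maps
$$\nabla:f(t)\mapsto f(t+3)-f(t)$$
on polynomials of degree at most $k'\le k$ with $f(0)=0$. In the lattice bases these are triangular, with determinant $3^{k'}k'!$. So $|\det U|=e^{O(k^3\log k)}$, and $U^{-1}$ has a common denominator $e^{O(k\log k)}$.

Suppose that $f$ vanishes to order $m\ge1$ at $0$, and put $q=\lceil k/m\rceil$. Its Taylor coefficients of order less than $m$ at $0,3,\dots,3q$ are at most $(Cq)^{Ck}\|\nabla f\|$. Newton's interpolation formula then gives $\|f\|\le(Cq)^{Ck}\|\nabla f\|$, with a larger $C$. So the $m$-th singular value of $\nabla^{-1}$ is at most $(Ck/m)^{Ck}$. Since $\log(1/t)$ is integrable at $0$, the inverses of the diagonal blocks are moderate. Hence $U^{-1}$ is moderate, and it has norm $e^{O(k\log k)}$.

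Gaussian elimination of $U$ gives a differential $d_E$ on $E_\Q$ and chain maps $i:E_\Q\to K_\Q$, $p:K_\Q\to E_\Q$ with
$$pi=1,\qquad1-ip=dU^{-1}+U^{-1}d.$$
The maps $i,p,d_E$ are moderate, with norms and denominators $e^{O(k\log k)}$.

Some maximal non-zero minor of $d$ contains $U$. It equals $\det U$ times a minor of size $O(k^2)$ of the Schur complement. So it is $e^{O(k^3\log k)}$, which proves (a).

The saturated lattices of cocycles and coboundaries in $E$ have covolume $e^{O(k^3\log k)}$, and every sublattice of $E$ has covolume at least $1$. This proves (b) for $E$, and the maps $i,p$ transfer it to $K$.

A non-zero integer matrix has $\det'\ge1$. So any product of non-zero singular values of $d_E$ is at least $e^{-O(k^3\log k)}$, and the pseudo-inverse $g_E$ of $d_E$ is moderate. For (c) take $g=U^{-1}+ig_Ep$.
\end{proof}

\begin{proposition}\label{gap}
For large $k$, the identity maps of $C(L)_\R$ and $C_c(L)_\R$ are homotopic to chain maps that factor through the restriction to $C_\partial(L)_\R$ and through $C_\partial(L)_\R[-1]$, respectively. All the maps and homotopies have norm $e^{O(k)}$.
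\end{proposition}
\begin{proof}
Again we may work with $\Ga(3)$. Let $X_i$ be an orthonormal basis of the traceless symmetric matrices, acting on $S^k_\R$ with its $SU(4)$-invariant metric. By the formula of Matsushima and Murakami \cite{MM}, the Laplacian on forms is the sum of a non-negative operator and of
$$\sum_iX_i^2+\sum_{i,j}\epsilon_i\iota_j[X_i,X_j],$$
where $\epsilon_i,\iota_j$ are exterior and interior multiplication. The second sum has norm $O(k)$. The first is the difference of the Casimir operators of $\mathfrak{sl}_4$ and $\mathfrak{so}_4$, so it is at least $\frac34k^2+3k-\frac12k(k+2)$. Hence for large $k$ the $L^2$ de Rham complex of the complete manifold $\Ga(3)\backslash X$ has a contraction of norm at most $1$.

Realize $\Ga(3)\backslash\overline X$ as a compact core of this manifold. Smooth Whitney forms map $C_c$ to the $L^2$ complex. De Rham smoothing, followed by integration over simplices, maps the $L^2$ complex to $C$. These operations use parallel transport along paths of bounded length, so their norms are $e^{O(k)}$. The same holds for the standard homotopy from their composite to the inclusion $j:C_c\to C$. Thus $j=dh+hd$ with $\|h\|\le e^{O(k)}$.

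Let $\pi:C\to C_c$ be the degreewise splitting of \eqref{ses}. The map $1-dh\pi-h\pi d$ vanishes on $C_c$. The map $1-d\pi h-\pi hd=(\pi d-d\pi)h$ factors through the connecting map.
\end{proof}

\begin{corollary}\label{det}
In the Voronoi complex, $\log\det'd_j=o(k^4)$ for all $j$.
\end{corollary}
\begin{proof}
By the proposition, $1-ba=dh+hd$ on $\Vor_\R$, for chain maps $a,b$ to and from $C_\partial[-1]$, all with norms $e^{O(k)}$. The operator $g'=h+bga$ is moderate and satisfies $dg'd=d$. The pseudo-inverse of $d$ is $g'$ composed with two orthogonal projections, so it is moderate. This bounds from below the product of the exceptional singular values in Theorem \ref{vor}(a).
\end{proof}

\section{Cohomology of $GL_4(\Z)$}

It remains to control the free parts. For $\chi=\det$, the boundary classes that do not extend to $\Ga$ (the ghost classes of \cite{H1}) span $H^4_c(L)_\Q$. We show that they are not highly divisible there, by restricting to $GL_2\times GL_2$. The maps of Steinberg modules used below are the product and coproduct considered in \cite{AMP}.

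\begin{lemma}\label{ghost}
For $\chi=\det$ we have $\rho_4(C_c(L))\ge-o(k^4)$.
\end{lemma}
\begin{proof}
The rank is $O(k)$ and $k!\,S^k\subset D^k$, so we may take $L=S^k\otimes\det$. Let $W_0=\langle e_1,e_2\rangle$ and $W_1=\langle e_3,e_4\rangle$, and let $M=GL_2(\Z)\times GL_2(\Z)$ preserve both. Concatenation of symbols and the projection $\mathrm{pr}:S^k\to S^kW_0$ define
$$\mathrm{res}:\Ext^1_\Ga(\St_4,L)\to E=\Ext^1_M(\St(W_0)\otimes\St(W_1),S^kW_0\otimes\det).$$
By the K\"unneth formula,
$$E_\Q=H^1_c(GL_2(\Z),S^k\Q^2\otimes\det)\otimes H^2_c(GL_2(\Z),\det).$$
This is the space of odd period polynomials, of dimension $m_{k+2}$. We claim that $\mathrm{res}$ is surjective over $\Q$.

Keeping only the chambers through a given plane $W$ defines an equivariant map
$$\St_4\to\bigoplus_{\dim W=2}\St(W)\otimes\St(\Q^4/W).$$
Given $y\in E_\Q$, inflate it to the stabilizer of $W_0$, include $S^kW_0$ in $S^k$, apply Shapiro's lemma, and pull back to $\St_4$. On the summand of $W$ the resulting cocycle takes values in $S^kW\otimes\det$.

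Only three $M$-orbits of planes contribute to the restriction of this class. The plane $W_0$ gives $\pm y$. The plane $W_1$ gives $0$, because $\mathrm{pr}$ kills $S^kW_1$. The third orbit is that of $\langle e_1,e_3\rangle$, whose stabilizer is a product $B_0\times B_1$ of triangular groups. There concatenated symbols map to multiples of the invariant element $[e_1,e_3]\otimes[\bar e_2,\bar e_4]$, and $\mathrm{pr}$ takes values in $\Q z_1^k$. So this contribution comes from $H^1(B_0\times B_1,\det\boxtimes\det)_\Q$. This space vanishes, since $H^0(B_i,\det)=0$ for both factors.

The claim follows. By Theorem \ref{rat}, $\mathrm{res}$ is then bijective over $\Q$. It comes from a fixed chain map, so it has norm $e^{O(k)}$. The group $E$ is computed by a complex of rank $O(k)$ with differentials of norm $e^{O(k)}$. Hence $E/\tors$ has covolume at least $e^{-O(k^2)}$. Now apply \eqref{cov}.
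\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a map $A\to B$ of finitely generated abelian groups, define its \emph{defect} as the index of its image in $B/\tors$ inside the saturation of that image.

Let $\chi=\det$, and let $\Lambda_1\to\Lambda_2\to\Lambda_3$ be the sequence $H^3(L)\to H^3_\partial(L)\to H^4_c(L)$ modulo torsion. It is short exact over $\Q$. Let $i_1,i_2$ be the two defects, and let $\overline\Lambda_1$ be the kernel of the second map. The group $\overline\Lambda_1/\Lambda_1$ is a subquotient of $H^4_c(L)_\tors$. So $i_1$ is small by Theorem \ref{symb}. By \eqref{cov} and Theorem \ref{bdry}(b),
$$i_2\cdot\covol(\Lambda_3)\cdot\covol(\overline\Lambda_1)\le e^{O(k^2)}\covol(\Lambda_2)\le e^{o(k^4)}.$$
Each factor on the left is at least $e^{-o(k^4)}$, by Lemma \ref{ghost} and Theorem \ref{bdry}(b). Hence each has logarithm $o(k^4)$. By Proposition \ref{gap}, restriction to the boundary distorts norms on $H^3(L)_\R$ by at most $e^{O(k)}$. So $\log\covol\Lambda_1=o(k^4)$ as well.

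The case $\chi=1$ is dual to this one. Thus, for all four lattices, all defects in the long exact sequence of \eqref{ses} are small, and $\rho_j(C_c(L))=o(k^4)$ for all $j$.

In an exact sequence $A_1\to A_2\to A_3\to A_4$, the order of $(A_3)_\tors$ is at most $|(A_2)_\tors|\,|(A_4)_\tors|$ times the defect of the first map. Together with Theorem \ref{bdry}(a) this gives
$$t_j(C(L))=t_j(C_c(L))+o(k^4)\qquad\text{for all }j.$$
By Theorem \ref{symb} both sides are $o(k^4)$ for $j\le4$. This holds for $L^\vee$ too, so by \eqref{PD} they are $o(k^4)$ for $j\ge6$.

Finally, apply \eqref{RT} to the Voronoi complex. By Corollary \ref{det} and the above, the right side is $t_5+o(k^4)$. By Theorem \ref{vor}(b), the left side is $-\Theta k^4/24+o(k^4)$. Since $t_5\ge0$, Theorem \ref{const} gives
$$t_5=\frac{\zeta(3)}{138240\,\pi^2}\,k^4+o(k^4).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
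Up to groups of bounded exponent with $O(k^3)$ generators, $H^i(SL_4(\Z),S^k)$ is the sum of the groups $H^i(\Ga,S^k\otimes\chi)$ for the two characters $\chi$. The kernel of restriction to a subgroup of finite index is also a group of this kind.
\end{proof}

\begin{thebibliography}{ABFG}\small
\bibitem[ABFG]{ABFG} M. Ab\'ert, N. Bergeron, M. Fraczyk, D. Gaboriau, On homology torsion growth, J. Eur. Math. Soc. 27 (2025).
\bibitem[AW]{AW} K. Ardakov, S. Wadsley, On irreducible representations of compact $p$-adic analytic groups, Ann. of Math. 178 (2013).
\bibitem[AGMY]{AGMY} A. Ash, P. Gunnells, M. McConnell, D. Yasaki, On the growth of torsion in the cohomology of arithmetic groups, arXiv:1608.05858.
\bibitem[AMP]{AMP} A. Ash, J. Miller, P. Patzt, Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n\Z$ and $GL_n\Z$, arXiv:2404.13776.
\bibitem[BD]{BD} J. Bajpai, T. Deng, Euler characteristics of $SL_4(\Z)$ and $GL_4(\Z)$, and their cohomological consequences, arXiv:2608.29796.
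\bibitem[BLLS]{BLLS} N. Bergeron, P. Linnell, W. L\"uck, R. Sauer, On the growth of Betti numbers in $p$-adic analytic towers, Groups Geom. Dyn. 8 (2014).
\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, The asymptotic growth of torsion homology for arithmetic groups, J. Inst. Math. Jussieu 12 (2013).
\bibitem[BB]{BB} R. Berman, S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, Invent. Math. 181 (2010).
\bibitem[BMZ]{BMZ} J.-M. Bismut, X. Ma, W. Zhang, Asymptotic torsion and Toeplitz operators, J. Inst. Math. Jussieu 16 (2017).
\bibitem[Bo]{Bo} A. Borel, The $L^2$-cohomology of negatively curved Riemannian symmetric spaces, Ann. Acad. Sci. Fenn. 10 (1985).
\bibitem[BS]{BS} A. Borel, J.-P. Serre, Corners and arithmetic groups, Comment. Math. Helv. 48 (1973).
\bibitem[BW]{BW} A. Borel, N. Wallach, Continuous cohomology, discrete subgroups, and representations of reductive groups, 2nd ed., AMS, 2000.
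\bibitem[By]{By} V. Bykovskii, Generating elements of the annihilating ideal for modular symbols, Funct. Anal. Appl. 37 (2003).
\bibitem[EGS]{EGS} P. Elbaz-Vincent, H. Gangl, C. Soul\'e, Perfect forms, K-theory and the cohomology of modular groups, Adv. Math. 245 (2013).
\bibitem[ES]{ES} G. Elek, E. Szab\'o, Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property, Math. Ann. 332 (2005).
\bibitem[Fu]{Fu} J. Fu, Curvature measures of subanalytic sets, Amer. J. Math. 116 (1994).
\bibitem[Fk]{Fk} S. Fukuhara, Modular forms, generalized Dedekind symbols and period polynomials, Math. Ann. 310 (1998).
\bibitem[Ga]{Ga} D. Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes, Publ. Math. IH\'ES 95 (2002).
\bibitem[H1]{H1} I. Horozov, Cohomology of $GL_4(\Z)$ with non-trivial coefficients, Math. Res. Lett. 21 (2014); numbering as in arXiv:math/0611847.
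\bibitem[H2]{H2} I. Horozov, Computations of cohomology of arithmetic groups, Part 1, arXiv:2609.28869.
\bibitem[Ka]{Ka} I. Kaplansky, The Weierstrass theorem in fields with valuations, Proc. Amer. Math. Soc. 1 (1950).
\bibitem[Lu]{Lu} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues, Geom. Funct. Anal. 4 (1994).
\bibitem[MaM]{MaM} S. Marshall, W. M\"uller, On the torsion in the cohomology of arithmetic hyperbolic 3-manifolds, Duke Math. J. 162 (2013).
\bibitem[MM]{MM} Y. Matsushima, S. Murakami, On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds, Ann. of Math. 78 (1963).
\bibitem[MP]{MP} W. M\"uller, J. Pfaff, On the growth of torsion in the cohomology of arithmetic groups, arXiv:1302.0742.
\bibitem[MR]{MR} W. M\"uller, F. Rochon, Exponential growth of torsion in the cohomology of arithmetic hyperbolic manifolds, arXiv:1903.06207.
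\bibitem[PR]{PR} J. Pfaff, J. Raimbault, On the torsion in symmetric powers on congruence subgroups of Bianchi groups, arXiv:1503.04785.
\bibitem[YC]{YC} Y. Yomdin, G. Comte, Tame geometry with application in smooth analysis, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}
\end{document}
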